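# Exponentially localized Wannier functions for non-periodic insulators in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every gapped, time-reversal symmetric insulator in dimension $d\le 3$ has an orthonormal basis of uniformly exponentially localized functions. No periodicity, ergodicity or weakness of disorder is assumed, and both lattice and continuum models are covered. Without time-reversal symmetry we find the complete obstruction in three dimensions, which is a function on $\mathbb R^3$ rather than a triple of Chern numbers. In every dimension, a Wannier basis, if it exists, can be chosen to decay at the same rate as the Fermi projection. Finally, every two-dimensional insulator has a basis with uniformly bounded second moments, so the endpoint clause of the localization dichotomy conjecture is false.

## 1. Introduction

### 1.1 Setting

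Let $\mathcal H=\ell^2(\mathbb Z^d;\mathcal K)$, where $\mathcal K$ is a separable Hilbert space. Write $\chi_S$ for the projection onto the sites in $S$, $X=(X_1,\dots,X_d)$ for the position operator, and $T_{xy}$ for the blocks of an operator $T$. For $\alpha\ge0$ put
$$\|T\|_\alpha=\sum_{v\in\mathbb Z^d}e^{\alpha|v|}\sup_x\|T_{x+v,x}\|.$$
This norm is submultiplicative and dominates the operator norm. We call $T$ *local* if $\|T\|_\alpha<\infty$ for some $\alpha>0$.

An *insulator* is a local orthogonal projection $P$ with $\sup_x\operatorname{tr}P_{xx}<\infty$. It is *time-reversal symmetric* if some antiunitary $\Theta$ commutes with $P$ and with every $\chi_x$.

A *Wannier basis with rate $\alpha>0$* is an orthonormal basis $(\psi_j)$ of $\operatorname{Ran}P$, with centres $c_j\in\mathbb Z^d$ and a bounded number of centres per site, such that
$$\|\psi_j(x)\|\le Ce^{-\alpha|x-c_j|}\qquad\text{for all }j,x.$$

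The choice $\mathcal K=L^2([0,1)^d;\mathbb C^n)$ gives $\mathcal H=L^2(\mathbb R^d;\mathbb C^n)$. A projection with kernel $|P(x,y)|\le Ce^{-\gamma|x-y|}$ is then an insulator, with $\|P\|_\alpha<\infty$ for all $\alpha<\gamma$. This includes the spectral projection of a Schrödinger operator onto a bounded isolated part of its spectrum [CT, Si, MMP].

### 1.2 Previous results

For periodic insulators with $d\le3$, time-reversal symmetry implies that a Wannier basis exists, and in general the Chern numbers are the only obstruction [Pa, BPC]. For translation-invariant bases, finite second moments already force the Chern numbers to vanish [MPPT].

The non-periodic problem goes back to Kohn and Onffroy [KO]. The following was known.

* **Dimension one.** Nenciu and Nenciu proved existence [NN2], following Kivelson [Ki]. Cornean, Nenciu and Nenciu obtained the optimal rate for quasi-one-dimensional systems [CNN].
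* **Dimension two.** The *localization dichotomy conjecture* [MMMP, MMP, LS], posed on $L^2(\mathbb R^2)$, asserts that three statements are equivalent: (a) a Wannier basis exists; (b) a basis with uniformly bounded second moments exists; (c) the Chern number vanishes. Marcelli, Moscolari and Panati proved (a)⇒(c) [MMP]. Lu and Stubbs showed that moments of order $2+\varepsilon$ suffice for (c), and left order $2$ open [LS]. In October 2026 Bols proved (a)⇔(c) on $\ell^2(\mathbb Z^2;\mathbb C^n)$, with an unspecified rate, using Lin's theorem [Bo].
* **Dimension three.** Existence was known for suitable deformations of periodic systems [NN1], and under extra gap hypotheses on projected position operators [LSW]. Necessary conditions in terms of Roe algebras appear in [LT, RP]. To our knowledge there was no general existence theorem.

### 1.3 Results

**Theorem A.** *Let $d\le3$, and let $P$ be a time-reversal symmetric insulator with $\|P\|_\alpha<\infty$, where $\alpha>0$. Then $P$ has a Wannier basis with rate $\alpha$. If $\Theta^2=1$, the basis vectors can be chosen to be fixed by $\Theta$.*

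In particular, every bounded isolated part of the spectrum of $-\Delta+V$ on $\mathbb R^3$, with $V$ real and uniformly locally $L^2$, has real, exponentially localized Wannier functions.

To describe the general obstruction we must say where $P\ne0$ lives. A set $Y\subset\mathbb Z^d$ *carries* $P$ if $\|\chi_xP\|\to0$ as $\operatorname{dist}(x,Y)\to\infty$. A *core* of $P$ is a set of the form $\{x:\|P_{xx}\|\ge\delta\}$, with $\delta>0$, that carries $P$. Cores exist by Lemma 2.2, and by definition any two are at finite Hausdorff distance. "Far from $Y$" means "at all points at distance greater than $R$ from $Y$, for some $R$". For a material that fills space, conditions imposed far from $Y$ are vacuous.

Let $d=3$ and let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. For $p\in\mathbb R^3$, the operator
$$D_p=\sum_{j=1}^3P(X_j-p_j)P\otimes\sigma_j\qquad\text{on }\operatorname{Ran}P\otimes\mathbb C^2$$
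has discrete spectrum (Lemma 4.1). Fix a smooth, odd, nondecreasing function $\tau$ with $\tau(t)=1$ for $t\ge1/4$. Put
$$U_P(p)=-\exp\big(i\pi\tau(D_p)\big),\qquad \det U_P(p)=e^{2\pi i\,u_P(p)},$$
with $u_P:\mathbb R^3\to\mathbb R$ continuous. We call $u_P$ the *Hall potential*. It is a smoothed spectral flow of $D_p$, and it changes by the Chern number, up to sign, across a Chern layer.

**Theorem B.** *Let $P\neq0$ be an insulator with core $Y$.*

1. *If $d=3$, then $P$ has a Wannier basis if and only if*
$$u_P\text{ is bounded, and equal to a single constant far from }Y.\tag{H}$$
2. *If $d=2$, then $P$ has a Wannier basis if and only if its Chern number vanishes. This holds both on the lattice and in the continuum.*

**Theorem C.** *Let $d$ be arbitrary. If an insulator $P$ has a Wannier basis with some rate, then it has one with rate $\alpha$ for every $\alpha>0$ such that $\|P\|_\alpha<\infty$.*

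This is optimal, since a basis with rate $\alpha$ gives $\|P\|_{\alpha'}<\infty$ for all $\alpha'<\alpha$.

**Theorem D.** *Let $d=2$. The range of every insulator, whatever its Chern number, has an orthonormal basis $(\psi_j)$ with centres $c_j$, a bounded number per site, such that $\sup_j\||X-c_j|\psi_j\|<\infty$.*

Theorems B(2) and D settle the localization dichotomy conjecture in its original continuum form: (a)⇔(c) is true, while (b) always holds. In particular, the threshold in [LS] is sharp.

### 1.4 Method

One step of our proof resembles the treatment of point defects by Ortner, Thomas and Chen [OTC]. They split a perturbation into a spatially confined part of finite rank and a part of small norm. The first is eliminated exactly by finite-dimensional algebra, and the second is absorbed by a Combes–Thomas estimate. As a result, defects affect prefactors but not decay exponents.

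In Section 3 we apply a similar splitting to infinitely many separated finite blocks at once. It removes the auxiliary orbitals that K-theory introduces, and so turns stable triviality into an actual basis. Section 4 decides stable triviality for $d=3$. Theorem C is the analogue for Wannier functions of the "prefactors only" conclusion of [OTC].

Uniform Roe algebras were applied to insulators in [Ku], and $D_p$ is a version of the localizer of [HL, Lo]. Besides textbook K-theory, the proofs use two cited results, both stated where needed: Kasparov's equivariant Bott periodicity and the real Pimsner–Voiculescu sequence. We do not estimate the prefactors.

## 2. Preliminaries

For insulators $P,P'$, possibly with different fibres, write $P\sim P'$ if there is a local $V$ with $V^*V=P$ and $VV^*=P'$. This equivalence relation respects direct sums, and $P_1+P_2\sim P_1\oplus P_2$ when $P_1P_2=0$.

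An insulator $Q$ is *atomic* if $Q_{xy}=0$ for $x\neq y$. We then say that it has $\operatorname{rank}Q_{xx}$ *orbitals* at $x$. Moving orbitals by uniformly bounded distances gives an equivalent atomic insulator. An atomic insulator is carried by $Y$ exactly when it has no orbitals far from $Y$.

Call $P$ *trivial* if it is equivalent to an atomic insulator. This holds if and only if $P$ has a Wannier basis: the basis vectors are the images of the orbitals under the partial isometry $V$. If $\|V\|_\alpha<\infty$, the basis has rate $\alpha$.

**Lemma 2.1** (Combes–Thomas).

(a) *If $T$ is local and $f$ is holomorphic near its spectrum, then $f(T)$ is local.*

(b) *Let $P,P'$ be insulators. If $T$ is a norm limit of local operators and $P'TP:\operatorname{Ran}P\to\operatorname{Ran}P'$ is bijective, then $P\sim P'$. In particular, $\|P-P'\|<1$ implies $P\sim P'$.*

*Proof.* (a) For a bounded $1$-Lipschitz function $\rho$,
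$$\|e^{\varepsilon\rho}Te^{-\varepsilon\rho}-T\|\le\|T\|_\varepsilon-\|T\|_0,$$
and this tends to $0$ with $\varepsilon$. Hence for small $\varepsilon$ the operators $e^{\varepsilon\rho}(T-z)^{-1}e^{-\varepsilon\rho}$ are bounded uniformly in $\rho$ and in $z$ on a fixed contour avoiding the spectrum. Taking $\rho=\min(|\cdot-y|,|x-y|)$ gives $\|((T-z)^{-1})_{xy}\|\le Ce^{-\varepsilon|x-y|}$. Now apply Cauchy's formula.

(b) Bijectivity is an open condition, so we may assume that $T=P'TP$ is local. Take $V=T(T^*T+1-P)^{-1/2}$. ∎

**Lemma 2.2.** *Every insulator $P\ne0$ has a core. Equivalent insulators are carried by the same sets.*

*Proof.* Let $Y=\{x:\|P_{xx}\|\ge\delta\}$ and let $N$ be its complement. Since $\|P_{xy}\|^2\le\|P_{xx}\|\|P_{yy}\|$,
$$\|\chi_NP\chi_N\|\le\sum_v\min\big(\delta,\sup_x\|P_{x+v,x}\|\big)<1$$
for small $\delta$. From $P^2=P$ we get
$$\chi_NP=S\chi_YP,\qquad S=(1-\chi_NP\chi_N)^{-1}\chi_NP.$$
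The operator $S$ is local. Hence $Y\ne\emptyset$, and $\|\chi_xP\|\le\sum_{y\in Y}\|S_{xy}\|\to0$ as $\operatorname{dist}(x,Y)\to\infty$.

If $V^*V=P$ and $VV^*=P'$, then $\|\chi_xP'\|=\|\chi_xVP\|\le\sum_y\|V_{xy}\|\,\|\chi_yP\|$. This gives the second claim. ∎

**Lemma 2.3.** *Every insulator is equivalent to one with a finite-dimensional fibre.*

*Proof.* Let $E_x$ be the spectral projection of $P_{xx}$ for $(\varepsilon^2,\infty)$, and let $E=\bigoplus_xE_x$. The ranks of the $E_x$ are uniformly bounded, and $\|(1-E)\chi_xP\|\le\varepsilon$. Therefore
$$\|(1-E)P\|\le\sum_v\min\big(\varepsilon,\sup_x\|P_{x+v,x}\|\big)\to0\qquad(\varepsilon\to0).$$
For small $\varepsilon$, the spectral projection $P'$ of $EPE$ for $(1/2,\infty)$ is local and satisfies $P'\le E$ and $\|P-P'\|<1$. Embed each $\operatorname{Ran}E_x$ isometrically in a fixed $\mathbb C^n$. ∎

## 3. Stable triviality implies triviality

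In this section $d$ is arbitrary and $P\ne0$ is an insulator with core $Y$.

**Lemma 3.1.** *There are a set $\Gamma\subset Y$ at finite Hausdorff distance from $Y$, an atomic $Q_0$ with one orbital at each point of $\Gamma$ and none elsewhere, and a local $V_0$ with $V_0^*V_0=Q_0$ and $V_0V_0^*\le P$.*

*Proof.* Let $\Gamma$ be a maximal $R$-separated subset of $Y$. At each $z\in\Gamma$ take as orbital a unit eigenvector of $P_{zz}$ with eigenvalue at least $\delta$. The diagonal entries of $Q_0PQ_0$ are then at least $\delta$. Its off-diagonal part has norm at most $\sum_{|v|\ge R}\sup_x\|P_{x+v,x}\|$, which is less than $\delta/2$ for large $R$. Put $V_0=PQ_0(Q_0PQ_0+1-Q_0)^{-1/2}$. ∎

**Theorem 3.2.** *If $P\oplus Q_1\sim Q_2$, where $Q_1,Q_2$ are atomic and carried by $Y$, then $P$ is trivial.*

*Proof.* We eliminate most of the auxiliary orbitals block by block. The few that remain can be supplied by $Q_0$, which is a summand of $P$.

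*Step 1: set-up.* Put $P'=P-V_0V_0^*$, so that $P\sim P'\oplus Q_0$. Move each orbital of $Q_0\oplus Q_1$ to a nearest point of $\Gamma$. This gives an equivalent atomic $Q$ supported on $\Gamma$, with at most $m$ orbitals per site for some $m$. By hypothesis there is a local $V$ with
$$V^*V=P'\oplus Q,\qquad VV^*=Q_2.$$

*Step 2: finite range plus small norm.* Obtain $T$ from $V$ by deleting the blocks with $|x-y|>r$, where $r$ is so large that $\|T-V\|\le1/10$. Since $Q_2$ is atomic, $T=Q_2T$.

For $B\subset\Gamma$, let $V_B$ and $T_B$ be the restrictions of $V$ and $T$ to $0\oplus\operatorname{Ran}(\chi_BQ)$. The map $V_B$ is an isometry, so $\|T_B^*T_B-1\|\le0.21$. The projection $G_B=T_B(T_B^*T_B)^{-1}T_B^*$ onto $\operatorname{Ran}T_B$ therefore satisfies
$$G_B\le Q_2,\qquad\|G_B-V_BV_B^*\|<1.\tag{3.1}$$
The same $r$ works for every $B$.

*Step 3: blocks with thin shells.* We use the standard ball-growing procedure [Aw]. Enumerate $\Gamma$. At stage $i$, let $\Gamma'$ be the set of points not yet removed and let $z$ be its first point. Put
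$$n_k=\#\{z'\in\Gamma':|z'-z|\le2rk\}.$$
Since $1\le n_k\le(4rk+1)^d$, there is $k\le k_0(m,r,d)$ with $n_{k+1}\le(1+1/m)n_k$. Let $B_i$ be the set counted by $n_k$, and let $S_i$ consist of the additional points counted by $n_{k+1}$. Remove both sets.

This partitions $\Gamma$ into sets $B_i,S_i$ with
$$\operatorname{dist}(B_i,B_j)>2r\quad(i\ne j),\qquad \sup_i\operatorname{diam}(B_i\cup S_i)<\infty,\qquad m|S_i|\le|B_i|.$$
Put $B=\bigcup_iB_i$ and $S=\bigcup_iS_i$.

*Step 4: exact elimination of the blocks.* The $r$-neighbourhoods of the $B_i$ are disjoint. Hence $G_B=\bigoplus_iG_{B_i}$, and $Q_2-G_B$ is block diagonal with blocks of uniformly bounded diameter and rank. Choosing an orthonormal basis in each block shows that $Q_2-G_B$ is trivial. By (3.1) and Lemma 2.1,
$$Q_2-G_B\ \sim\ Q_2-V_BV_B^*\ \sim\ P'\oplus\chi_SQ.$$
So $P'\oplus\chi_SQ$ is trivial.

*Step 5: absorbing the shells.* There are at most $m|S_i|\le|B_i|$ orbitals of $Q$ in $S_i$. Move them to distinct points of $B_i$. This shows that $\chi_SQ\sim Q_0'$ for an atomic $Q_0'\le Q_0$. Consequently
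$$P\sim P'\oplus Q_0\sim(P'\oplus\chi_SQ)\oplus(Q_0-Q_0'),$$
and both summands are trivial. ∎

## 4. The obstruction in three dimensions

Let $d=3$, and fix a nonempty set $Y$ that carries $P$.

### 4.1 The Hall potential is an invariant

Let $\mathcal D_p=\sigma\cdot(X-p)$ on $\mathcal H\otimes\mathbb C^2$, so that $\mathcal D_p^2=|X-p|^2$. A local operator $T$ preserves the domain of $\mathcal D_p$, and $[\mathcal D_p,T]=\sigma\cdot[X,T]$ is bounded and independent of $p$. In particular, the off-diagonal part of $\mathcal D_p$ with respect to $P$ is bounded. Hence $D_p=P\mathcal D_pP$ is self-adjoint on $\operatorname{Ran}P\otimes\mathbb C^2$.

**Lemma 4.1.** *Let $\Lambda>0$, and let $H$ be self-adjoint on $\operatorname{Ran}P\otimes\mathbb C^2$ with $\|H\|\le\Lambda$. The spectral subspace of $D_p+H$ for $[-\Lambda,\Lambda]$ has bounded dimension, and it is zero for $p$ far from $Y$. Both statements are uniform in $p$ and $H$.*

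*Proof.* A unit vector $\psi$ in this subspace satisfies
$$\||X-p|\psi\|=\|\mathcal D_p\psi\|\le2\Lambda+\|[\mathcal D_p,P]\|=:\rho.$$
Let $\chi$ be the projection onto the ball of radius $2\rho$ about $p$. By Chebyshev's inequality, $\langle\psi,P\chi P\psi\rangle\ge3/4$. So the dimension is at most $\frac83\operatorname{tr}(\chi P\chi)$, and it is zero if $\|\chi P\|^2<3/4$. ∎

Call a unitary-valued map $U$ on $\mathbb R^3$ *tame* if it is uniformly norm continuous, $\operatorname{rank}(U(p)-1)$ is bounded, and $U(p)=1$ far from $Y$. Call a real function *negligible* if it is continuous, bounded, and zero far from $Y$. For tame $U$, let $\Delta(U)$ be the class of $\det U$ in the group
$$C(\mathbb R^3,S^1)\big/\{e^{2\pi iu}:u\text{ negligible}\}.$$
For tame $U$ and $U'$,
$$\sup_p\|U(p)-U'(p)\|<1\quad\Longrightarrow\quad\Delta(U)=\Delta(U'),\tag{4.1}$$
because $(2\pi i)^{-1}\operatorname{tr}\log(U^*U')$ is negligible.

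The function $f=-e^{i\pi\tau}-1$ is smooth and compactly supported. By Fourier inversion and Duhamel's formula, $\|f(D+H)-f(D)\|\le C\|H\|$ for self-adjoint $D$ and bounded self-adjoint $H$. Together with Lemma 4.1, this shows that $U_P$ is tame and that $u_P$ is Lipschitz. Moreover,
$$\text{(H)}\iff\Delta(U_P)=1.\tag{4.2}$$
Indeed, if $\operatorname{dist}(\cdot,Y)$ is unbounded, then the constant in (H) is an integer, since $U_P=1$ far from $Y$. If $\operatorname{dist}(\cdot,Y)$ is bounded, then all constants are negligible.

**Lemma 4.2.** *If $P\sim P'$, then $\Delta(U_P)=\Delta(U_{P'})$. If $P$ is trivial, then (H) holds.*

*Proof.* Let $V$ be local with $V^*V=P$ and $VV^*=P'$. Then $V^*D'_pV=D_p+H$, where $H$ is bounded, self-adjoint and independent of $p$. The maps $-\exp(i\pi\tau(D_p+sH))$, $0\le s\le1$, are tame and uniformly Lipschitz in $s$. The first claim follows from (4.1).

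For an atomic insulator, the eigenvalues of $D_p$ come in pairs $\pm|x-p|$, so the determinant is $1$. ∎

### 4.2 The kernel of $\Delta$

Let $\mathcal B\subset\ell^\infty(\mathbb Z^3)$ be the closure of the functions that vanish far from $Y$. It is a direct limit of finite-dimensional commutative algebras. Hence $K_1(\mathcal B)=0$, and $K_0(\mathcal B)$ is the group $M$ of bounded integer-valued functions that vanish far from $Y$. With $\mathbb Z^3$ acting by translations, put
$$\mathcal A=\mathcal B\rtimes\mathbb Z^3,\qquad\mathcal E=(\mathcal B\otimes C_0(\mathbb R^3))\rtimes\mathbb Z^3.$$

Concretely, $\mathcal A$ is the norm closure of the finite-range operators on $\ell^2(\mathbb Z^3)$ supported within bounded distance of $Y$. An insulator with fibre $\mathbb C^n$ that is carried by $Y$ belongs to $M_n(\mathcal A)$.

We realize $\mathcal E$ as operator-valued functions of $p\in\mathbb R^3$. The element $b\otimes f$ acts on $\ell^2(\mathbb Z^3)$ as $b(X)f(X-p)$, and the group acts by shifts. This realization is faithful: the sets $\{(x,x-p):x\in\mathbb Z^3\}$ are the orbits of the free action on $\mathbb Z^3\times\mathbb R^3$, so the regular representation is a sum of copies of these representations.

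Let $\mathcal E_R$ be the C\*-algebra of bounded, uniformly continuous functions $a$ such that $a(p)$ is supported in the ball of radius $R$ about $p$ and vanishes when $\operatorname{dist}(p,Y)>R$. Then
$$\mathcal E=\overline{\textstyle\bigcup_R\mathcal E_R}.$$
Indeed, the union contains a dense set of generators of $\mathcal E$. Conversely, $a\in\mathcal E_R$ is a finite combination of shifts, with coefficients $(x,t)\mapsto a(x-t)_{x,x-v}$ in $C_c(\mathbb R^3;\mathcal B)$.

We use the following theorem of Kasparov [Ka, §3.11 and §5].

> **Equivariant Bott periodicity.** The cycle $(C_0(\mathbb R^3)\otimes\mathbb C^2,\ \sigma\cdot t)$ defines an invertible class $\beta\in KK_1^{\mathbb Z^3}(\mathbb C,C_0(\mathbb R^3))$. Consequently, for a separable $\mathbb Z^3$-algebra $\mathcal C$, the Kasparov product with the descent of $1_{\mathcal C}\otimes\beta$ is an isomorphism $K_0(\mathcal C\rtimes\mathbb Z^3)\to K_1((\mathcal C\otimes C_0(\mathbb R^3))\rtimes\mathbb Z^3)$, natural in $\mathcal C$.

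Apply this to the separable invariant subalgebras of $\mathcal B$ and pass to the direct limit. We obtain an isomorphism $\Phi:K_0(\mathcal A)\to K_1(\mathcal E)$.

In our realization the descended cycle is $(\mathcal E\otimes\mathbb C^2,(\mathcal D_p)_p)$, with $\mathcal A$ acting by functions that are constant in $p$. For a local projection $P\in M_n(\mathcal A)$, the product with $[P]$ is the compressed cycle $(D_p)_p$. The standard identification $KK_1(\mathbb C,\mathcal E)=K_1(\mathcal E)$ sends a cycle $D$ to the unitary $-\exp(i\pi\tau(D))$. Thus
$$\Phi[P]=[U_P],\tag{4.3}$$
where $U_P$ is extended by the identity on $\operatorname{Ran}(1-P)\otimes\mathbb C^2$.

By polar decomposition, each unitary in $1+M_n(\mathcal E)$ is a uniform limit of unitaries in $\bigcup_R(1+M_n(\mathcal E_R))$, and these are tame. A path between tame unitaries can therefore be replaced by a finite chain of tame unitaries to which (4.1) applies. So $\Delta$ defines a homomorphism on $K_1(\mathcal E)$, which can be computed from any tame representative.

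**Lemma 4.3.** *If $\xi\in K_1(\mathcal E)$ and $\Delta(\xi)=1$, then $\xi=\Phi([Q_2]-[Q_1])$ for some atomic $Q_1,Q_2$ carried by $Y$.*

*Proof.* Tile $\mathbb R^3$ by the unit cubes centred at the points of $\mathbb Z^3$, and let $\Sigma_k$ be the $k$-skeleton. Restriction to $p\in\Sigma_k$ gives the quotient
$$\mathcal E^k=(\mathcal B\otimes C_0(\Sigma_k))\rtimes\mathbb Z^3.$$
Let $J_k$ be the kernel of $\mathcal E^k\to\mathcal E^{k-1}$, with $J_0=\mathcal E^0$. The open $k$-cells form $\binom3k$ free orbits. Hence $J_k$ is a sum of $\binom3k$ copies of $\mathcal B\otimes C_0(\mathbb R^k)\otimes\mathbb K$, where $\mathbb K$ denotes the compact operators. By Bott periodicity,
$$K_1(J_0)=K_1(J_2)=0,\qquad K_1(J_1)=M^3,\qquad K_1(J_3)=M.$$
The identification for $J_1$ records the winding number of the determinant along each edge. Every class in $K_1(J_1)$ has a tame representative, namely a rank-one loop of constant speed on each edge.

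*The class $\xi$ vanishes on $\Sigma_1$.* Since $K_1(\mathcal E^0)=0$, the image of $\xi$ in $K_1(\mathcal E^1)$ comes from $K_1(J_1)$. So it is represented by a tame $W$ on $\Sigma_1$ that equals $1$ at all vertices.

The definition of $\Delta$, and the proof that it depends only on the $K_1$-class, apply verbatim over $\Sigma_1$. Hence $\det W=e^{2\pi iu}$ with $u$ negligible on $\Sigma_1$. The function $u$ is integer-valued at the vertices, and $W$ has winding number $u(w')-u(w)$ along the edge from $w$ to $w'$. Define
$$h(p)=\sum_{w\in\Sigma_0}u(w)\max(0,1-|p-w|)\,\chi_{w+(\frac12,\frac12,\frac12)},\qquad p\in\Sigma_1.$$
Because $u$ is negligible, $h$ is a self-adjoint element of $\mathcal E^1$. The unitary $e^{2\pi ih}$ lies in $1+J_1$ and has the same winding numbers as $W$. Therefore $[W]=[e^{2\pi ih}]=0$ in $K_1(\mathcal E^1)$.

*The class $\xi$ comes from the open cubes.* Since $K_1(J_2)=0$, the map $K_1(\mathcal E^2)\to K_1(\mathcal E^1)$ is injective. So $\xi$ vanishes in $K_1(\mathcal E^2)$, and hence comes from $K_1(J_3)$.

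The map
$$b(t)=-e^{i\pi\tau(\sigma\cdot t)}=-\cos(\pi\tau(|t|))-i\sin(\pi\tau(|t|))\,\frac{\sigma\cdot t}{|t|}$$
has degree $\pm1$ from the unit cube modulo its boundary to $SU(2)$. It is thus a Bott generator. Hence $K_1(J_3)$ is generated by the unitaries $1+\chi_S\otimes(b-1)$, where $S\subset\mathbb Z^3$ lies within bounded distance of $Y$. In our realization this unitary is exactly $U_{\chi_S}$, whose class is $\Phi[\chi_S]$ by (4.3). ∎

### 4.3 Proof of Theorem B(1)

Necessity is Lemma 4.2. Conversely, assume (H), with $Y$ a core of $P$. By Lemmas 2.2 and 2.3, $P\sim\tilde P$ for an insulator $\tilde P\in M_n(\mathcal A)$. By (4.2), Lemma 4.2 and (4.3), $\Delta(\Phi[\tilde P])=1$. Lemma 4.3 and the injectivity of $\Phi$ give
$$[\tilde P]+[Q_1]=[Q_2]\quad\text{in }K_0(\mathcal A).\tag{4.4}$$

Let $Y_R$ be the $R$-neighbourhood of $Y$. The algebra $\mathcal A$ is the direct limit of its unital corners $\chi_{Y_R}\mathcal A\chi_{Y_R}$. So there is $Q_3=\chi_{Y_R}\otimes1_k$ such that $\tilde P\oplus Q_1\oplus Q_3$ and $Q_2\oplus Q_3$ are Murray–von Neumann equivalent over $\mathcal A$. Lemma 2.1(b) now gives
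$$P\oplus(Q_1\oplus Q_3)\sim Q_2\oplus Q_3.$$
By Theorem 3.2, $P$ is trivial. ∎

## 5. Consequences

We regard an insulator on $\mathbb Z^d$, $d<3$, as one on $\mathbb Z^3$ supported on $\mathbb Z^d\times\{0\}$. This does not affect triviality, because Wannier centres lie within bounded distance of that subspace and can be projected onto it.

**Proof of Theorem A.** Let $J$ be an antiunitary on $\mathbb C^2$ with $J\sigma_jJ^{-1}=-\sigma_j$ for all $j$. Then $\Theta\otimes J$ conjugates $D_p$ to $-D_p$. The nonzero eigenvalues therefore cancel in pairs in the determinant, and
$$\det U_P(p)=(-1)^{\dim\ker D_p}.$$
By continuity $u_P$ is constant, so (H) holds and $P$ is trivial. Theorem C, proved independently in Section 6, gives the rate $\alpha$.

Now suppose $\Theta^2=1$. Choose a $\Theta$-fixed orthonormal basis in each fibre, so that $P$ acts on a real Hilbert space. The arguments of Sections 2, 3 and 6 hold over $\mathbb R$, with Lemma 2.1 obtained by complexification. So does the deduction following (4.4). It remains to prove (4.4) over $\mathbb R$.

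Let $\mathcal A_k=\mathcal B_{\mathbb R}\rtimes\mathbb Z^k$ for $0\le k\le 3$. The algebra $\mathcal A_0$ is a direct limit of algebras $\mathbb R^n$, so $KO_j(\mathcal A_0)=0$ for $j=-1,-2,-3$. The real Pimsner–Voiculescu sequence [Sch] contains the exact segments
$$KO_j(\mathcal A_k)\to KO_j(\mathcal A_{k+1})\to KO_{j-1}(\mathcal A_k).$$
By induction, $KO_j(\mathcal A_k)=0$ for $k-3\le j\le-1$. It follows that $KO_0(\mathcal A_0)\to KO_0(\mathcal A_3)$ is onto, which is (4.4). ∎

**Proof of Theorem B(2).** Up to a sign convention, the Chern number is the Fredholm index $\operatorname{Ch}(P)=\operatorname{ind}(P\zeta P)$ on $\operatorname{Ran}P$, where $\zeta$ is multiplication by the phase of $x_1+ix_2$. This index agrees with the Chern marker used in the conjecture [ASS, EGS, MMP].

Put $Z=P(X_1+iX_2)P$. For $p=(0,0,t)$,
$$D_p=\begin{pmatrix}-t&Z^*\\ Z&t\end{pmatrix}.$$
Its eigenvalues are $-t$ on $\ker Z$, $t$ on $\ker Z^*$, and pairs $\pm\sqrt{t^2+s^2}$ for the nonzero singular values $s$ of $Z$. Hence
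$$u_P(0,0,t)=\text{const}-\tfrac12\tau(t)\operatorname{ind}Z.\tag{5.1}$$

Let $\langle X\rangle=(1+|X|^2)^{1/2}$. The operator $P\langle X\rangle P\ge1$ is self-adjoint on $\operatorname{Dom}Z$, so it maps this domain bijectively onto $\operatorname{Ran}P$. The difference $Z-(P\zeta P)(P\langle X\rangle P)$ is bounded, because $X_1+iX_2-\zeta\langle X\rangle$ and $[\langle X\rangle,P]$ are bounded. By Lemma 4.1, $\operatorname{Dom}Z$ embeds compactly in $\operatorname{Ran}P$. Therefore $\operatorname{ind}Z=\operatorname{Ch}(P)$.

The function $u_P$ is Lipschitz, and locally constant far from $Y$. So it equals constants $u_\pm$ on the half-spaces $\pm p_3>R$, and it is bounded. Any point far from $Y$ reaches one of these half-spaces along a vertical ray on which the distance to $Y$ increases. Thus (H) holds if and only if $u_+=u_-$. By (5.1), $u_+-u_-=-\operatorname{Ch}(P)$. ∎

**Example.** Place in each plane $x_3=k$ either a fixed periodic insulator of Chern number $1$ or its complex conjugate. Let $c_k=\pm1$ be the resulting Chern numbers. Applying (5.1) layer by layer, on each vertical line, shows that $u_P$ depends only on $p_3$ and changes by $-c_k$ across layer $k$. So a Wannier basis exists if and only if
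$$\sup_{m\le n}\Big|\sum_{k=m}^nc_k\Big|<\infty.$$
For independent fair signs the averaged Hall conductivity vanishes, yet almost surely there is no Wannier basis. The periodic criterion therefore does not extend to three-dimensional ergodic systems by averaging the Chern numbers.

## 6. No loss in the exponent

We first prove an Oka principle in the form we need, following the Cartan–Grauert method as developed by Bost [Bs]. A reflection argument then restores orthonormality.

### 6.1 Weighted algebras and frames

For a nonempty compact convex set $F\subset\mathbb R^d$, put $h_F(v)=\max_{a\in F}a\cdot v$. Let $W(F)$ be the Banach algebra of block matrices with
$$\|T\|_F=\sum_ve^{h_F(v)}\sup_x\|T_{x+v,x}\|<\infty.$$
Write $W(0)$ for $W(\{0\})$. For $a\in F$, the formula $(T_a)_{xy}=e^{a\cdot(x-y)}T_{xy}$ defines a homomorphism $W(F)\to W(0)$. It is an isomorphism when $F=\{a\}$.

In §6.1 and §6.2 everything may depend continuously on a parameter in a compact space $\Omega$. That is, $W(F)$ may be replaced by $C(\Omega,W(F))$. We omit $\Omega$ from the notation.

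Fix a projection $q$ with $q_{xy}=0$ for $x\ne y$. Let $G(F)$ be the group of invertible elements of $qW(F)q$, and let $G_0(F)$ be its identity component.

A *frame* of an idempotent $e$ over $F$ is an element $V\in eW(F)q$ having an inverse $V^{-1}\in qW(F)e$, meaning that $V^{-1}V=q$ and $VV^{-1}=e$. Two frames differ by right multiplication by an element of $G(F)$. We record five facts.

**(F1) Truncation.** The finite-range truncations of $T\in W(F)$ converge to $T$. It follows that $a\mapsto T_a$ is continuous, and that $\|T\|_{F'}$ is continuous in $F'\subset F$ for the Hausdorff metric.

**(F2) Approximation.** If $S\subset F$, then $G_0(F)$ is dense in $G_0(S)$. Indeed, each element of $G_0(S)$ is a finite product of exponentials, and the exponents can be truncated.

**(F3) Factorization.** Suppose a hyperplane cuts $F$ into closed parts $F_1,F_2$ that meet in $S$. Then
$$W(F)=W(F_1)\cap W(F_2),\qquad G_0(S)=G_0(F_1)\,G_0(F_2).$$

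The first identity holds because $h_F=\max(h_{F_1},h_{F_2})$. Also $h_S=\min(h_{F_1},h_{F_2})$, since every segment from $F_1$ to $F_2$ meets $S$. Assign each diagonal $v$ to an index attaining this minimum. This gives bounded linear maps $\pi_i:W(S)\to W(F_i)$ with $\pi_1+\pi_2=\mathrm{id}$, and they commute with multiplication by $q$. By the inverse function theorem, the map $T\mapsto e^{\pi_1T}e^{\pi_2T}$ covers a neighbourhood of the identity in $G(S)$. Combining this with (F2) gives the second identity.

**(F4) Thickening.** Let $e\in W(F)$ and let $V$ be a frame of $e$ over $S\subset F$. Then $V$ can be approximated in $W(S)$ by an element that is a frame over every convex $F'$ with $S\subset F'\subset F$ sufficiently close to $S$.

To see this, let $A$ and $B$ be long truncations of $V$ and $V^{-1}$, and put $\tilde V=eAq$ and $\tilde V'=qBe$. Both $\tilde V'\tilde V-q$ and $\tilde V\tilde V'-e$ have norm less than $1$ over $S$, and hence over $F'$ by (F1). So $\tilde V$ has a left and a right inverse over $F'$.

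**(F5) Reference frames.** Let $e\in W(F)$ and $a_0\in F$. Any frame $\Psi$ of $e_{a_0}$ in $W(0)$ extends to a continuous family of frames $\Psi_a$ of $e_a$, $a\in F$.

One may take $\Psi_a=e_{a(n)}\cdots e_{a(1)}\Psi$, where $a(j)=a_0+\frac jn(a-a_0)$ and $n$ is large. Consecutive idempotents are then so close that each factor maps frames to frames.

Given such a family, call a frame $V$ over a convex set $F'\subset F$ *compatible* if $\Psi_a^{-1}V_a\in G_0(0)$ for some $a\in F'$. By continuity, this then holds for all $a\in F'$.

### 6.2 The Oka principle

**Proposition 6.1.** *For every $F$, every fibre and every parameter space:*

(i) *in the situation of (F5), $e$ has a compatible frame over $F$;*

(ii) *if $g\in G(F)$ and $g_a\in G_0(0)$ for some $a\in F$, then $g\in G_0(F)$.*

*Proof.* We first show that (i) for $F$ implies (ii) for $F$. By Whitehead's lemma there is a path $w_t$, $0\le t\le 1$, in $GL_2(qW(F)q)$ from $q\oplus q$ to $g\oplus g^{-1}$. Then $e_t=w_t(q\oplus0)w_t^{-1}$ is a closed loop of idempotents.

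Choose a path $k_t$ in $G(0)$ from $q$ to $g_a^{-1}$. Then $(w_t)_a(k_t\oplus0)$ is a closed loop of frames of $(e_t)_a$. By (i), with parameter space $\Omega\times S^1$, there is a closed loop $V_t$ of frames of $e_t$ over $F$.

Write $w_t^{-1}V_t=h_t\oplus0$ with $h_t\in G(F)$. The equality $V_0=V_1$ says that $g=h_0h_1^{-1}$. The path $h_0h_t^{-1}$ joins $q$ to $g$, which proves (ii).

We now prove (i) by induction on $\dim F$. It is immediate when $F$ is a point. Otherwise, choose a linear functional $\ell$ that is not constant on $F$. By induction, each slice $F\cap\{\ell=s\}$ has a compatible frame. By (F4), so does a thin slab around that slice. By compactness, $F$ is cut into finitely many consecutive slabs, each with a compatible frame.

We glue these one at a time. Let $V_1,V_2$ be compatible frames over adjacent slabs $F_1,F_2$ with common slice $S$. By (ii) for $S$, we have $V_1^{-1}V_2\in G_0(S)$. By (F3), $V_1^{-1}V_2=g_1g_2$ with $g_i\in G_0(F_i)$. The block matrix
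$$V_1g_1=V_2g_2^{-1}$$
and its inverse lie in $W(F_1)\cap W(F_2)$. It is therefore a compatible frame over $F_1\cup F_2$. ∎

### 6.3 Proof of Theorem C

After enlarging the fibre, we may assume that $P$ and an equivalent atomic $q$ act on the same space. Put
$$F_k=\{a\in\mathbb R^k\times\{0\}:|a|\le\alpha\},\qquad 0\le k\le d.$$
Then $\|\cdot\|_{F_d}=\|\cdot\|_\alpha$, so $P\in W(F_d)$. Note that the adjoint maps $W(F)$ isometrically onto $W(-F)$.

Call a frame *unitary* if $V^{-1}=V^*$. By hypothesis, $P$ has a unitary frame over $F_0=\{0\}$. Suppose that it has a unitary frame $V$ over $S=F_{k-1}$. We construct one over $F_k$.

Let $F^+=F_k\cap\{a_k\ge0\}$. Apply Proposition 6.1(i) to $F^+$, with $a_0=0$ and $\Psi=V$. It gives a frame $V_+$ over $F^+$, and $V_+^{-1}V\in G_0(S)$ by part (ii). By (F2) we may modify $V_+$ so that it is arbitrarily close to $V$ in $W(S)$. Since $S=-S$, the product $V_+^*V_+$ is then a self-adjoint element of $qW(S)q$ that is arbitrarily close to $q$.

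For $T\in W(S)$, let $\pi T$ consist of the diagonals of $T$ with $v_k<0$, plus one half of each diagonal with $v_k=0$. We have $h_{F^+}(v)=h_S(v)$ when $v_k\le0$, so $\pi$ maps $W(S)$ boundedly into $W(F^+)$. If $T=T^*$, then $\pi T+(\pi T)^*=T$.

Hence the map
$$T\mapsto(e^{\pi T})^*e^{\pi T},$$
on the real Banach space of self-adjoint elements of $qW(S)q$, has derivative equal to the identity at $0$. By the inverse function theorem, $V_+^*V_+=(e^{\pi T})^*e^{\pi T}$ for some $T$.

Put $\hat V=V_+e^{-\pi T}$. This is a frame over $F^+$, and $\hat V^*\hat V=q$. Therefore
$$\hat V^*=\hat V^*P=\hat V^*\hat V\hat V^{-1}=\hat V^{-1}\in W(F^+).$$
Thus $\hat V$ and $\hat V^*$ both lie in $W(F^+)\cap W(-F^+)=W(F_k)$, and $\hat V$ is a unitary frame over $F_k$.

After $d$ steps we obtain $V$ with $V^*V=q$, $VV^*=P$ and $\|V\|_\alpha<\infty$. ∎

## 7. The second-moment endpoint

**Proof of Theorem D.** We adapt the mixing construction of Bourgain [Bg]. Let $Y$ be a core of $P$.

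Suppose first that $\operatorname{dist}(\cdot,Y)$ is unbounded on the plane. Then some vertical line in $\mathbb R^3$ lies in the region where $U_P=1$. So $u_+=u_-$ in the proof of Theorem B(2), and $P$ has a Wannier basis.

Otherwise, the set $\Gamma$ of Lemma 3.1 is relatively dense in the plane. Applying $V_0$ to the orbitals of $Q_0$ gives orthonormal vectors $\varphi_z\in\operatorname{Ran}P$, $z\in\Gamma$, that are uniformly exponentially localized at $z$.

Call a vector *decaying* if it decays exponentially, with constants that may depend on the vector. Choose decaying vectors $\eta_1,\eta_2,\dots$ whose span is dense in $\operatorname{Ran}P$, for example images under $P$ of finitely supported vectors.

Suppose that we have built a finite orthonormal set $\mathcal O\subset\operatorname{Ran}P$ of decaying vectors whose span contains $\eta_1,\dots,\eta_{n-1}$. If the span also contains $\eta_n$, pass to the next step. If not, let $\theta$ be the normalized component of $\eta_n$ orthogonal to $\mathcal O$, and let $\Pi$ be the projection onto the span of $\mathcal O\cup\{\theta\}$. For large $L$ put
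$$I=\{z\in\Gamma:L\le|z|\le2L\},\qquad N=|I|,\qquad\text{so that}\quad cL^2\le N\le CL^2.$$

For $z\in I$, the norm $\|\Pi\varphi_z\|$ is exponentially small in $L$. So the Gram matrix of the vectors $(1-\Pi)\varphi_z$, $z\in I$, is exponentially close to the identity. Applying its inverse square root gives orthonormal decaying vectors $\varphi'_z\in\operatorname{Ran}P$ that are orthogonal to $\mathcal O\cup\{\theta\}$.

Each difference $\varphi_z'-\varphi_z$ is a combination, with exponentially small coefficients, of $O(L^2)$ vectors $\phi$ with $\|\langle X\rangle\phi\|=O(L)$. Hence $\|\langle X\rangle(\varphi'_z-\varphi_z)\|$ is exponentially small in $L$. Define
$$\bar\varphi=N^{-1/2}\sum_{z\in I}\varphi'_z,\qquad\psi_z=\varphi'_z+N^{-1/2}(\theta-\bar\varphi).$$
The vector $\psi_z$ is the image of $\varphi'_z$ under the reflection that exchanges $\bar\varphi$ and $\theta$. So the $\psi_z$ are orthonormal, decaying and orthogonal to $\mathcal O$, and $N^{-1/2}\sum_z\psi_z=\theta$.

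Once $L$ is large enough, we have for all $z\in I$
$$\||X-z|\varphi'_z\|\le C,\qquad\||X-z|\theta\|\le3L,\qquad\||X-z|\bar\varphi\|\le CL,$$
where $C$ depends only on $V_0$. For the last bound, note that up to an exponentially small error $\bar\varphi$ is the image under $V_0$ of a unit vector supported in $I$, and that $[X_j,V_0]$ is bounded. It follows that
$$\||X-z|\psi_z\|\le C+\frac{(C+3)L}{\sqrt N}\le C',$$
with $C'$ independent of $n$.

Add the vectors $\psi_z$, with centres $z$, to $\mathcal O$. The span now contains $\eta_n$. Use disjoint annuli at different steps, so that all centres are distinct. The union over all steps is the required basis. ∎
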